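\documentclass{amsart}
\usepackage{amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{xrem}{Remark}
\numberwithin{equation}{section}
\newcommand{\Cdb}{\mathbb C}
\newcommand{\Ndb}{\mathbb N}
\newcommand{\Uf}{\mathcal U}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title[Open projections and amenability]{Open projections and amenability:
Separable amenable operator algebras which are not $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We show that a separable amenable operator algebra need not
be isomorphic to a $C^*$-algebra.  This answers the question left open by the
nonseparable example of Choi, Farah, and Ozawa.  By twisting a UHF algebra with
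open projections from its second dual we obtain a one parameter family of
simple, unital, separable, amenable operator algebras.  No two of these are
isomorphic, and only the untwisted one is isomorphic to a $C^*$-algebra.
Moreover, every separable nuclear $C^*$-algebra which is not of type I has
arbitrarily small perturbations which are amenable and not isomorphic to any
$C^*$-algebra.  We also construct a separable amenable operator algebra which
is not isomorphic to any operator algebra with a contractive approximate
identity.
\end{abstract}

\maketitle

\section{Introduction and notation}

Building on work of Ortega, R{\o}rdam, and Thiel \cite{ORT}, Blecher and Neal
\cite{BN} used open projections to extend part of the comparison theory of
$C^*$-algebras to {\em operator algebras}, that is, to norm closed subalgebras
of $B(H)$.  They cautioned against expecting a classification theory in that
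generality, where projections and hereditary subalgebras may be scarce.  Now the
$C^*$-algebras that one does classify are simple, separable, and amenable.
Whether this class has any essentially nonselfadjoint members is a special case
of an old question (see e.g.\ \cite{CL,Ru,CFO}): {\em is every amenable operator
algebra isomorphic to a $C^*$-algebra?}  We show that the answer is negative
for separable algebras, and even for simple unital ones with plenty of
projections.

The answer is known to be positive for uniform algebras \cite{Sh}, for algebras
of compact operators \cite{Wi,Gi}, for commutative subalgebras of finite von
Neumann algebras \cite{Ch}, and indeed, by a theorem of Marcoux and Popov
\cite{MP}, for all commutative operator algebras.  It is also positive for unital
algebras with amenability constant $1$ (see \cite[Section 7.4]{BLM}).  In the
other direction, Choi, Farah, and Ozawa \cite{CFO} found a nonseparable
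counterexample inside $\ell^\infty(\Ndb,M_2)$; see also \cite{Vi}.  Their
obstruction is an uncountable one, and their algebra is an increasing union of
separable subalgebras which are each similar to a $C^*$-algebra.  They left the
separable case open, and as far as we know it has remained so.

Our basic example is easy to describe.  Let $\Omega_0$ be the set of finitely
supported sequences with entries in $\{-1,0,1\}$.  If the nonzero entries of
$\omega\in\Omega_0$ are $s_1,\dots,s_m$, in that order, put
\begin{equation}\label{h}
h(\omega)=s_1s_2+s_2s_3+\cdots+s_{m-1}s_m .
\end{equation}
Fix $t>0$, and form the Hilbert space with an orthogonal basis
$(\delta_\omega)_{\omega\in\Omega_0}$ for which
$\|\delta_\omega\|=e^{th(\omega)}$.  The matrix algebra $M_3^{\otimes n}$ acts on
the first $n$ entries of $\omega$, and we take the norm closure of the union of
these algebras.  Wherever $\omega$ is cut in two, at most one term of
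\eqref{h} crosses the cut, and this makes the algebra amenable.  On the other
hand two entries interact however many zeros lie between them, and this turns
out to be impossible in a $C^*$-algebra.

To make the last point precise, in Section \ref{inv} we attach to each operator
algebra $A$ an isomorphism invariant $\kappa(A)\in[0,\infty]$ which vanishes for
$C^*$-algebras.  In Section \ref{uhf} we realize the example above as a
subalgebra $A(t)$ of the second dual of the UHF algebra $M_{3^\infty}$, by
conjugating matrix subalgebras with elements built from open projections.  Our
main result, Theorem \ref{main}, is that $\kappa(A(t))=t$.  Thus the $A(t)$ are
pairwise nonisomorphic, although they have the same second dual and the same
monoid of idempotents as $M_{3^\infty}$.  In Section \ref{pert} we show that
{\em every} separable $C^*$-algebra which is not of type I has arbitrarily small
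perturbations with $\kappa>0$, and that these can be taken amenable if the
$C^*$-algebra is nuclear (Theorem \ref{gen}).  In an appendix we give a separable
amenable operator algebra which no renorming brings into the class of
approximately unital operator algebras.

Conjugating a spin chain by the exponential of an interaction with bounded energy
across cuts is a familiar device in statistical mechanics; see e.g.\ \cite{Ar}.
We were led to it by Johnson's example \cite{J2} of close $C^*$-algebras admitting
no isomorphism close to the identity.  We do not settle the weak* form of the
question, namely whether the second dual of every amenable operator algebra is
isomorphic to a von Neumann algebra.

We turn to notation.  The letter $A$ is reserved for operator algebras and $B$
for $C^*$-algebras, and $B^1$ is the unitization of $B$.  {\em Isomorphic} always
means isomorphic as Banach algebras; in particular an algebra which is similar to
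a $C^*$-algebra is isomorphic to it.  A {\em representation} is a bounded
homomorphism into $B(H)$ for a Hilbert space $H$.  It is {\em irreducible} if it is
nonzero and has no nontrivial closed invariant subspace.  Every representation
$\pi$ has a unique weak* continuous extension $\bar\pi$ to the second dual, and
this is a homomorphism with the same norm.  We write $\Ad(S)$ for the map
$x\mapsto SxS^{-1}$, and will often use the inequality
\begin{equation}\label{exp}
\|\Ad(e^{x})(b)-b\|\le (e^{2\|x\|}-1)\,\|b\| ,
\end{equation}
which holds because $\Ad(e^x)$ is the exponential of the derivation $[x,\cdot\,]$.
The {\em Kadison-Kastler distance} $d(A,B)$ between two subalgebras of a
$C^*$-algebra is the Hausdorff distance between their unit balls \cite{KK}.
A projection in $B^{**}$ is {\em open} if it is the weak* limit of an increasing net
in $B_+$ \cite{Ake}.  We write cai for `contractive approximate identity'.  For
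background on operator algebras and their open projections see
\cite{BLM,BHN,BN}.

By \cite{J1}, a Banach algebra $A$ is {\em amenable} iff there is a bounded net
$(d_i)$ in the projective tensor product $A\hat\otimes A$ with
$$ad_i-d_ia\to0,\qquad \mult(d_i)\,a\to a,\qquad a\in A,$$
where $\mult(x\otimes y)=xy$.  We say that $A$ is $K$-{\em amenable} if the net may
be chosen with $\|d_i\|\le K$.  A $C^*$-algebra is amenable iff it is nuclear
\cite{Co,H2}.

\begin{lemma}\label{af}  Suppose that $A$ is the closure of an increasing sequence
of subalgebras $\theta_n(B_n)$, where each $B_n$ is a finite dimensional
$C^*$-algebra and each $\theta_n$ is a homomorphism of norm at most $K$.  Then $A$ is
separable and $K^2$-amenable.
\end{lemma}

\begin{proof}  Let $d_n=\int\theta_n(u)\otimes\theta_n(u^*)\,du$, the integral being
over the unitary group of $B_n$ with its Haar probability measure.  Then
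$\|d_n\|\le K^2$, and $ad_n=d_na$ and $\mult(d_n)a=a$ for all $a\in\theta_n(B_n)$.
\end{proof}

\section{A central sequence invariant for operator algebras}\label{inv}

A {\em central sequence} in $A$ is a bounded sequence $(w_j)$ in $A$ with
$\|w_ja-aw_j\|\to0$ for all $a\in A$.  In a $C^*$-algebra the adjoint of a central
sequence is central.  This has a consequence which can be stated without mentioning
the involution.  We fix a free ultrafilter $\Uf$ on $\Ndb$.

\begin{definition}  Let $c\ge0$.  A representation $\rho:A\to B(H)$ is
$c$-{\em conformal} if for each central sequence $(w_j)$ in $A$ there is a number
$\lambda\ge0$ such that
$$e^{-c}\lambda\|\xi\|\le\lim_{j\to\Uf}\|\rho(w_j)\xi\|\le e^{c}\lambda\|\xi\|,
\qquad\xi\in H .$$
We write $\kappa(A)$ for the infimum of those $c$ for which every irreducible
representation of $A$ is similar to a $c$-conformal one.
\end{definition}

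Isomorphisms preserve central sequences and irreducible representations, so
isomorphic algebras have the same $\kappa$.

\begin{proposition}\label{zero}  If $A$ is isomorphic to a $C^*$-algebra then
$\kappa(A)=0$.
\end{proposition}

\begin{proof}  We may assume that $A$ is a $C^*$-algebra.  By Haagerup's theorem
\cite{H1}, a representation of a $C^*$-algebra which has a cyclic vector is similar
to a $*$-representation.  So it is enough to show that an irreducible
$*$-representation $\pi$ is $0$-conformal.  If $(w_j)$ is central then so is
$(w_j^*w_j)$.  Hence the weak operator limit of $\pi(w_j^*w_j)$ along $\Uf$ commutes
with $\pi(A)$, and is a scalar $\lambda^2$ with $\lambda\geq 0$.  Thus
$\lim_{j\to\Uf}\|\pi(w_j)\xi\|=\lambda\|\xi\|$ for all $\xi$.
\end{proof}

The next lemma is the source of all our lower bounds.  Here and below the
letter $s$ ranges over $\{1,-1\}$, and in $w_j^s$ it is an index and not an exponent.

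\begin{lemma}\label{low}  Let $\rho:A\to B(H)$ be an irreducible representation,
and let $t\ge0$.  Suppose that there are a selfadjoint $\ell\in B(H)$ and two central
sequences $(w_j^s)_j$ in $A$ such that for all $\xi\in H$ and both $s$,
\begin{equation}\label{hyp}
\|\rho(w_j^s)\xi\|\to\|e^{ts\ell}\xi\|\qquad\text{and}\qquad
\|(\ell-s)\rho(w_j^s)\xi\|\to0 .
\end{equation}
Then $\kappa(A)\ge t$.
\end{lemma}

\begin{proof}  Given a norm $|\cdot|$ on $H$ equivalent to the original one, define
seminorms indexed by finite words ${\bf s}=s_1\cdots s_m$ of signs, by
$|\xi|_{\emptyset}=|\xi|$ and
$$|\xi|_{s_1\cdots s_m}=\lim_{j\to\Uf}|\rho(w_j^{s_1})\xi|_{s_2\cdots s_m} .$$
For the original norm we claim that
\begin{equation}\label{word}
\|\xi\|_{\bf s}=e^{th({\bf s})}\,\|e^{ts_1\ell}\xi\| ,
\end{equation}
with $h$ as in \eqref{h}.  For $m=1$ this is the first half of \eqref{hyp}.  The
second half gives $(e^{ts_2\ell}-e^{ts_1s_2})\rho(w_j^{s_1})\xi\to0$, so that
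$$\|e^{ts_2\ell}\rho(w_j^{s_1})\xi\|\to e^{ts_1s_2}\|e^{ts_1\ell}\xi\| .$$
Now \eqref{word} follows by induction on $m$.

Suppose that $\Ad(S)\circ\rho$ is $c$-conformal, and let $\lambda_1,\lambda_{-1}$ be
the numbers belonging to our two central sequences.  Put $|\xi|=\|S\xi\|$.  Again by
induction,
\begin{gather*}
e^{-mc}\lambda_{s_1}\cdots\lambda_{s_m}|\xi|\le|\xi|_{\bf s}\le
e^{mc}\lambda_{s_1}\cdots\lambda_{s_m}|\xi| ,\\
\|S^{-1}\|^{-1}\|\xi\|_{\bf s}\le|\xi|_{\bf s}\le\|S\|\,\|\xi\|_{\bf s} .
\end{gather*}
In particular $\lambda_{\pm1}>0$.  Let ${\bf s}$ consist of $m$ plus signs followed by
$m$ minus signs, and let ${\bf s}'$ be the alternating word of length $2m$ beginning
with a plus.  These words have the same first letter and the same product of
$\lambda$'s, while $h({\bf s})=2m-3$ and $h({\bf s}')=1-2m$.  So for $\xi\ne0$,
$$e^{t(4m-4)}=\frac{\|\xi\|_{\bf s}}{\|\xi\|_{{\bf s}'}}\le
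\|S\|\,\|S^{-1}\|\,\frac{|\xi|_{\bf s}}{|\xi|_{{\bf s}'}}\le
\|S\|\,\|S^{-1}\|\,e^{4mc} .$$
Letting $m\to\infty$ gives $t\le c$.
\end{proof}

\section{Twisting a UHF algebra by open projections}\label{uhf}

In this section $B=M_3\otimes M_3\otimes\cdots$, and $B_n$ is the product of the first
$n$ factors, with $B_0=\Cdb1$.  We index the matrix units $e_{ij}$ of $M_3$ by
$\{-1,0,1\}$.  The diagonal of $B$ is then $D=C(\Omega)$, where
$\Omega=\{-1,0,1\}^{\Ndb}$, and it is generated by $1$ and the coordinate functions
$z_n(\omega)=\omega_n$.  We regard bounded Borel functions on $\Omega$ as elements of
$D^{**}\subset B^{**}$.  Such a function which depends only on the coordinates after
the $n$th lies in the weak* closure of $C^*(1,z_{n+1},z_{n+2},\dots)$, and so commutes
with $B_n$.

For $n\ge0$ let $\ell_n(\omega)$ be the last nonzero entry among
$\omega_1,\dots,\omega_n$, and let $r_n(\omega)$ be the first nonzero entry among
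$\omega_{n+1},\omega_{n+2},\dots$.  In each case the value is $0$ if there is no such
entry.  Then $\ell_n\in B_n$, whereas $r_n$ is not continuous.  It is the difference
of two orthogonal open projections in $B^{**}$, corresponding to the open sets on
which $r_n=\pm1$.  We have
$$\ell_{n+1}=z_{n+1}+(1-z_{n+1}^2)\,\ell_n,\qquad
r_n=z_{n+1}+(1-z_{n+1}^2)\,r_{n+1},$$
and therefore
$$\ell_{n+1}r_{n+1}+\ell_nz_{n+1}=\ell_nr_n+z_{n+1}r_{n+1}.$$
Fix $t\ge0$, and define commuting positive invertible elements of $B^{**}$ by
$$R_n=e^{t\ell_nr_n},\qquad T_n=e^{t\ell_nz_{n+1}},\qquad U_n=e^{tz_{n+1}r_{n+1}} .$$
These and their inverses have norm at most $e^t$.  Also $T_n\in D\cap B_{n+1}$, the
element $U_n$ commutes with $B_n$, and
\begin{equation}\label{key}
R_{n+1}T_n=R_nU_n .
\end{equation}
Define $\theta_n:B_n\to B^{**}$ by $\theta_n(b)=R_nbR_n^{-1}$, and set
$A_n=\theta_n(B_n)$.  By \eqref{key},
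\begin{equation}\label{inc}
\theta_n(b)=\theta_{n+1}(T_nbT_n^{-1})=T_n\theta_{n+1}(b)T_n^{-1},\qquad b\in B_n .
\end{equation}
Hence $A_n\subset A_{n+1}$.

\begin{definition}  We write $A(t)$ for the norm closure of $\bigcup_nA_n$ in $B^{**}$.
\end{definition}

Of course $A(0)=B$.  Since $\theta_n$ fixes $D\cap B_n$, we have $D\subset A(t)$.  So
the weak* closure of $A(t)$ is an algebra containing $R_n^{\pm1}$, and hence containing
$B_n$.  That is, $A(t)$ is weak* dense in $B^{**}$.  Consequently, if $\pi$ is a
$*$-representation of $B$ then $\bar\pi|_{A(t)}$ is irreducible iff $\pi$ is.

For $y\in M_3$ let $y^{(n+1)}$ be the copy of $y$ in the $(n+1)$st factor of $B$, and
put
$$\gamma_n(y)=\theta_{n+1}(T_n\,y^{(n+1)}\,T_n^{-1}) .$$
This defines a homomorphism $\gamma_n:M_3\to A_{n+1}$ of norm at most $e^{4t}$.  By
\eqref{inc} its range commutes with $A_n$, and together with $A_n$ generates
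$A_{n+1}$.  In particular $(\gamma_n(y))_n$ is a central sequence in $A(t)$.

\begin{proposition}\label{basic}  The algebra $A(t)$ is unital, separable, simple, and
$e^{4t}$-amenable.  It is generated as a Banach algebra by two elements, and
$d(A(t),B)\le2(e^{2t}-1)$.
\end{proposition}

\begin{proof}  Since $\|\theta_n\|\le e^{2t}$, Lemma \ref{af} gives separability and
amenability.

Let $q$ be a nonzero bounded homomorphism from $A(t)$ into a Banach algebra.  Then
$q\circ\theta_n$ is injective, as $B_n$ is simple.  If $b\in B_n$ then there is a
nonzero projection $p\in B_n$ with $b^*bp=\|b\|^2p$.  Applying $q\circ\theta_n$ we get
$$\|b\|^2\le\|q(\theta_n(b^*b))\|\le e^{2t}\|q\|\,\|b\|\,\|q(\theta_n(b))\| .$$
It follows that
\begin{equation}\label{below}
\|a\|\le e^{4t}\|q\|\,\|q(a)\|
\end{equation}
for $a\in A_n$, and hence for all $a\in A(t)$.  So $A(t)$ has no nontrivial closed
ideals, and being unital it is simple.

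The function $x=1+\sum_{n\geq 1}4^{-n}z_n$ is strictly positive and one-to-one on
$\Omega$, so it generates $D$.  Let $g$ be a cyclic permutation of $\{-1,0,1\}$, and
let $$y=\sum_{n\geq 0}2^{-n}\gamma_n\Big(\sum_ie_{g(i),i}\Big).$$  The projections
$\gamma_n(e_{ii})$ lie in $D$ and commute with $\gamma_k(M_3)$ for $k\ne n$.  Hence
$\gamma_n(e_{g(i),g(i)})\,y\,\gamma_n(e_{ii})=2^{-n}\gamma_n(e_{g(i),i})$.  These
elements generate $\gamma_n(M_3)$, so $x$ and $y$ generate $A(t)$.

By \eqref{exp}, every contraction in $B_n$ is within $e^{2t}-1$ of $A_n$, and vice
versa.  Rescaling the approximant into the unit ball at most doubles the error.
\end{proof}

\begin{proposition}\label{reps}  Every unital representation $\rho$ of $A(t)$ is
similar to $\bar\pi|_{A(t)}$ for some $*$-representation $\pi$ of $B$.  Also,
$A(t)^{**}$ is isomorphic to $B^{**}$.
\end{proposition}

\begin{proof}  Let $\mu$ be the weak* continuous extension of $\rho|_D$ to $D^{**}$.
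Define homomorphisms $\pi_n$ on $B_n$, of norm at most $e^{4t}\|\rho\|^3$, by
$$\pi_n(b)=\mu(R_n)^{-1}\rho(\theta_n(b))\,\mu(R_n) .$$
The elements $z_k$ with $k>n$ lie in $A(t)$ and commute with $A_n$.  So $\mu(U_n)$
commutes with $\rho(A_n)$.  Since $T_n\in D$, equations \eqref{inc} and \eqref{key} give,
for $b\in B_n$,
\begin{align*}
\pi_{n+1}(b)&=\mu(R_{n+1}T_n)^{-1}\rho(\theta_n(b))\,\mu(R_{n+1}T_n)\\
&=\mu(R_nU_n)^{-1}\rho(\theta_n(b))\,\mu(R_nU_n)=\pi_n(b).
\end{align*}
Thus the $\pi_n$ extend to a representation $\pi$ of $B$, with values in the weak*
closure of $\rho(A(t))$.  It agrees with $\rho$ on $D$, so $\bar\pi$ agrees with $\mu$
on $D^{**}$.  Hence
$$\bar\pi(\theta_n(b))=\mu(R_n)\pi_n(b)\mu(R_n)^{-1}=\rho(\theta_n(b)),$$
and $\rho=\bar\pi|_{A(t)}$.  The signed permutation matrices in $\bigcup_nB_n$ form a
locally finite group of unitaries with dense span in $B$.  A bounded representation
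of an amenable group is similar to a unitary one \cite{Dix}.  So $\pi$ is similar to a
$*$-representation.

For the last assertion, represent $A(t)^{**}$ as a weak* closed unital subalgebra of
some $B(H)$, and let $\rho$ be the inclusion of $A(t)$.  The above yields a weak*
continuous homomorphism $\bar\pi:B^{**}\to A(t)^{**}$ which is the identity on $A(t)$.
The inclusion $A(t)\subset B^{**}$ extends to a weak* continuous homomorphism in the
opposite direction.  These maps are mutually inverse, since $A(t)$ is weak* dense on
both sides.
\end{proof}

\begin{theorem}\label{main}  We have $\kappa(A(t))=t$ for every $t\ge0$.
Consequently the simple, unital, separable, amenable operator algebras $A(t)$ are
pairwise nonisomorphic, and for $t>0$ the algebra $A(t)$ is not isomorphic to any
$C^*$-algebra.
\end{theorem}

\begin{proof}  By Proposition \ref{zero}, only the first assertion needs proof.

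($\ge$) \ Let $\Omega_0\subset\Omega$ be the set of finitely supported sequences, and
let $\pi$ be the usual irreducible $*$-representation of $B$ on $\ell^2(\Omega_0)$,
in which the $n$th factor acts on the $n$th entry.  Write $(\epsilon_\omega)$ for the
standard orthonormal basis.  The map $\bar\pi$ takes Borel functions to
multiplication operators, and $\rho=\bar\pi|_{A(t)}$ is irreducible.  Let
$\ell(\omega)$ be the last nonzero entry of $\omega\in\Omega_0$, with $\ell(0)=0$, and
view $\ell$ as a multiplication operator.  Put $w_n^s=\gamma_n(e_{s,0})$.

Suppose that $\omega$ is supported in $\{1,\dots,n\}$, and let $\omega'$ be $\omega$
with its $(n+1)$st entry changed to $s$.  The function $R_{n+1}T_n$ has value $1$ at
$\omega$, and value $e^{ts\ell(\omega)}$ at $\omega'$.  Hence
$$\rho(w_n^s)\,\epsilon_\omega=e^{ts\ell(\omega)}\epsilon_{\omega'},\qquad
\ell(\omega')=s .$$
So \eqref{hyp} holds for finite linear combinations $\xi$ of basis vectors, and by
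boundedness for all $\xi$.  By Lemma \ref{low}, $\kappa(A(t))\ge t$.

($\le$) \ Irreducible representations of $A(t)$ are unital.  So by Proposition
\ref{reps} it suffices to show that $\bar\pi|_{A(t)}$ is $t$-conformal for each
irreducible $*$-representation $\pi$ of $B$.  We suppress $\bar\pi$ from the notation.
Limits along $\Uf$ are taken in the weak operator topology.

We first check that $\theta_n(b)\to b$ strongly for $b\in B_k$.  For $n>k$ let $q_n$ be
the characteristic function of the set of $\omega$ with
$\omega_{k+1}=\cdots=\omega_n=0$ and $r_n(\omega)\ne0$.  Both $q_n$ and
$(1-q_n)\ell_nr_n$ depend only on the coordinates after the $k$th, so they commute with
$b$.  Hence $(\theta_n(b)-b)(1-q_n)=0$.  Now $q_n\to0$ pointwise on $\Omega$, and hence
strongly, which proves the claim.

Let $(w_j)$ be a central sequence in $A(t)$, and put
$$M=\lim_{j\to\Uf}w_j^*w_j,\qquad N_n=\lim_{j\to\Uf}w_j^*R_n^{-2}w_j,\qquad
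N=\lim_{n\to\Uf}N_n .$$
Then $e^{-2t}M\le N_n\le e^{2t}M$, and so the same inequalities hold for $N$.  Fix $n$.
The elements $y_j=R_n^{-1}w_jR_n$ asymptotically commute with $B_n$, and so do their
adjoints, since $B_n$ is selfadjoint.  Therefore
$R_nN_nR_n=\lim_{j\to\Uf}y_j^*y_j$ commutes with $B_n$.  This says that
$$\langle N_n\theta_n(b)\xi,\eta\rangle=\langle N_n\xi,\theta_n(b^*)\eta\rangle$$
for $b\in B_n$ and all vectors $\xi,\eta$.  Letting $n\to\Uf$ and using the previous
paragraph, we find that $Nb=bN$ for all $b\in\bigcup_kB_k$.  So $N$ is a scalar
$\lambda^2$, and $e^{-2t}\lambda^2\le M\le e^{2t}\lambda^2$.  Since
$\langle M\xi,\xi\rangle=\lim_{j\to\Uf}\|w_j\xi\|^2$, this is what was required.
\end{proof}

\begin{xrem}  (1) \ By \eqref{below}, $A(t)$ is isomorphic to its image on
$\ell^2(\Omega_0)$.  Putting $\delta_\omega=e^{th(\omega)}\epsilon_\omega$ identifies
this image with the algebra in the introduction.  Indeed $h-\ell_nr_n$ is the sum of a
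function of the first $n$ entries and a function of the remaining ones.

(2) \ The amenability constant of $A(t)$ tends to $1$ as $t\to0$, and $A(t)$ has two
generators.  Neither can be improved: there is no unital counterexample with constant
$1$ \cite[Section 7.4]{BLM}, and there is none with one generator \cite{MP}.

(3) \ Since $A(t)$ is the closure of a unital chain of copies of $M_{3^n}$, the
idempotent matrices over $A(t)$, modulo the relation $xy\sim yx$, form the monoid
$\mathbb Z[\frac13]_+$ for every $t$.  So Glimm's classification of UHF algebras
\cite{Gl1} does not extend to amenable operator algebras.

The comparison theory of \cite{BN} does notice the twist.  Let $t>0$, and consider the
projections $p=\gamma_0(e_{00})$ and $q=\gamma_0(e_{11})$, which are of the form $xy$
and $yx$.  If they were Blackadar equivalent in $A(t)$ then by
\cite[Theorem 5.1 and Lemma 3.2]{BN} they would be Murray-von Neumann equivalent in the
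$C^*$-algebra $\Delta=A(t)\cap A(t)^*$.  On $\ell^2(\Omega_0)$ this algebra commutes with
$e^{2t\ell}$, the weak limit of $\rho(w_n^1)^*\rho(w_n^1)$.  As
$\ker\ell=\Cdb\epsilon_0$, the vector state at $\epsilon_0$ is a character of $\Delta$.
But it takes the value $1$ at $p$ and $0$ at $q$.

(4) \ If $C$ is any nonzero separable $C^*$-algebra then
$\kappa(A(t)\otimes_{\min}C)\ge t$.  To see this apply Lemma \ref{low} to
$\rho\otimes\sigma$, $\ell\otimes1$, and $w_n^s\otimes u_n$, where $\sigma$ is an
irreducible $*$-representation of $C$ and $(u_n)$ is a cai for $C$.  In particular, for
$t>0$ the stabilization of $A(t)$ is not isomorphic to a $C^*$-algebra either.
\end{xrem}

\section{Perturbations of general $C^*$-algebras}\label{pert}

Christensen, Sinclair, Smith, White, and Winter proved that a $C^*$-algebra
sufficiently close to a separable nuclear $C^*$-algebra is isomorphic to it
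\cite{CSSWW}.  Roydor proved that a weak* closed algebra with a normal virtual diagonal
which is close enough to an injective von Neumann algebra is similar to it \cite{Roy}.
We now show that for norm closed nonselfadjoint perturbations the corresponding
statement fails at every separable $C^*$-algebra which is not of type I.  The first
step is to find substitutes for the elements $z_n$ and $e_{s,0}^{(n)}$ of the last
section.  A sequence of contractions in $B$ will be made to act on a Hilbert space
through a fixed $*$-representation $\pi$, and we write $b\xi$ for $\pi(b)\xi$.

\begin{lemma}\label{cs}  Let $B$ be a separable $C^*$-algebra which is not of type I.
There are an irreducible $*$-representation $\pi$ of $B$ on a separable space $H$, and
central sequences of contractions $(y_m)$ and $(v_m^s)_m$ in $B$, with $y_m=y_m^*$, such
that for all $\xi\in H$ and both $s$,
\begin{equation}\label{three}
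\|y_m\xi\|\to0,\qquad\|v_m^s\xi\|\to\|\xi\|,\qquad\|(y_m-s)v_m^s\xi\|\to0 .
\end{equation}
\end{lemma}

\begin{proof}  By Glimm's theorem \cite{Gl2} there is an irreducible
$*$-representation $\pi$ whose range contains no nonzero compact operator.  The same is
then true of $\pi(B)+\Cdb I$.  Let $F\subset B$ and $X\subset H$ be finite, and let
$\delta>0$.  By separability, it is enough to find contractions $y=y^*$ and $v^s$ in $B$
which commute with $F$ to within $\delta$, and satisfy \eqref{three} on $X$ to within
$\delta$.

Kishimoto, Ozawa, and Sakai \cite{KOS} showed that for any irreducible
$*$-representation of any $C^*$-algebra $B$, and any such $F,X,\delta$, there are
$x_1,\dots,x_k\in B$ with the following properties.  The element $e=\sum_ix_ix_i^*$ is a
contraction with $e\xi=\xi$ for $\xi\in X$, and the map $\Phi(b)=\sum_ix_ibx_i^*$
satisfies
$$\|[a,\Phi(b)]\|\le\delta\|b\|,\qquad a\in F,\ b\in B .$$
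The same formula defines a strongly continuous map $\Phi$ on $B(H)$.

By Voiculescu's theorem \cite{Vo}, $\pi$ is approximately unitarily equivalent to its
infinite multiple.  Selecting two summands far out in that multiple, we obtain
sequences of isometries $(V_n^s)_n$ on $H$ such that $V_n^1$ and $V_n^{-1}$ have
orthogonal ranges, $\|[V_n^s,\pi(b)]\|\to0$ for $b\in B$, and $(V_n^s)^*\to0$ strongly.
(Recall that $s$ is an index.)  Let $Z_n=\sum_ssV_n^s(V_n^s)^*$.  These are selfadjoint
contractions which asymptotically commute with $\pi(B)$, tend to $0$ strongly, and
satisfy $Z_nV_n^s=sV_n^s$.  Moreover $\Phi(V_n^s)-V_n^s\pi(e)$ and $\Phi(Z_n)-Z_n\pi(e)$
tend to $0$ in norm.  Hence for $\xi\in X$,
$$\Phi(Z_n)\xi\to0,\qquad\Phi(V_n^s)\xi-V_n^s\xi\to0,\qquad
(\Phi(Z_n)-s)\Phi(V_n^s)\xi\to0 .$$
Fix a large $n$.  By Kaplansky's density theorem we may approximate $Z_n$ and $V_n^s$
strongly by the images of contractions $b=b^*$ and $b^s$ in $B$.  If the approximation is
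good enough then $y=\Phi(b)$ and $v^s=\Phi(b^s)$ are as desired.
\end{proof}

\begin{theorem}\label{gen}  Let $B$ be a separable $C^*$-algebra which is not of type I,
and let $\delta>0$.  View $B$ as the constant sequences in
$B_\infty=\ell^\infty(B)/c_0(B)$.  Then there is a separable closed subalgebra $A$ of
$B_\infty$ such that $d(A,B)<\delta$, and $A$ is not isomorphic to any $C^*$-algebra.  If
$B$ is nuclear then $A$ may be chosen to be amenable.
\end{theorem}

\begin{proof}  Choose $\varepsilon\in(0,1)$ with
$2\varepsilon/(1-\varepsilon)<\delta$, and then $t>0$ with $e^{2t}-1<\varepsilon$.  Take
$\pi,H,y_m,v_m^s$ from Lemma \ref{cs}.  Let $(b_n)$ and $(\xi_n)$ be dense sequences in
$B$ and $H$.

{\em The induction.} \ We construct automorphisms $\alpha_n$ of $B$, each of the form
$\Ad(S)$ for an invertible $S\in B^1$, together with selfadjoint contractions
$\ell_n\in B$, contractions $w_n^s\in B$, and finite dimensional subspaces
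$E_n\subset B$.  We start with $\alpha_0={\rm id}$, $\ell_0=0$, and $E_0=\{0\}$, and for
$n\ge1$ we require the following.
\begin{enumerate}
\item[(1)] If $k\le n$, $0\ne a\in E_k$, and $\sigma\in[-1,1]$, then
$$\|\Ad(e^{t\sigma\ell_n})(\alpha_n(a))-\alpha_k(a)\|<\varepsilon\|\alpha_k(a)\| .$$
\item[(2)] $\|\alpha_n(w_n^s)\|\le2$, and $\|\alpha_n([w_n^s,a])\|\le2^{-n}\|a\|$ for
$a\in E_{n-1}$.
\item[(3)] $\|(\alpha_n(a)-\alpha_{n-1}(a))\xi_i\|\le2^{-n}\|a\|$ for $a\in E_{n-1}$ and
$i\le n$.  Also $\|(\ell_n-\ell_{n-1})\eta\|\le2^{-n}$ if $\eta$ is $\xi_i$ or
$\alpha_k(w_k^s)\xi_i$, with $i\le n$ and $k<n$.
\item[(4)] For $i\le n$ we have $\|(\ell_n-s)\alpha_n(w_n^s)\xi_i\|\le2^{-n}$, and
$$\big|\,\|\alpha_n(w_n^s)\xi_i\|-\|e^{ts\ell_{n-1}}\xi_i\|\,\big|\le2^{-n}.$$
\item[(5)] $E_n$ contains $w_n^s$ and $\alpha_n^{-1}(b_n)$, and it contains $a$, $aa'$,
and $[w_n^s,a]$ for all $a,a'\in E_{n-1}$.
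\end{enumerate}
Suppose that stage $n-1$ is complete.  For a large $m$, put
$T=\exp(t\ell_{n-1}y_m)$ and
\begin{gather*}
\alpha_n=\Ad(T)\circ\alpha_{n-1},\qquad w_n^s=v_m^s,\\
\ell_n=y_m+(1-|y_m|)^{\frac12}\,\ell_{n-1}\,(1-|y_m|)^{\frac12}.
\end{gather*}
Then $\|T^{\pm1}\|\le e^t$.  Also $\ell_n$ lies between the two elements
$y_m\pm(1-|y_m|)$, so it is a contraction.  We check that (2), (3), (4), and the cases
$k<n$ of (1), hold for all large $m$.

For (1), work in $\ell^\infty(B^1)/c_0(B^1)$, with sequences indexed by $m$.  The class
$y$ of $(y_m)$ commutes with $B^1$ there.  So the class of $e^{t\sigma\ell_n}T$ is
$$e^{t\sigma y}\,\exp\big(t\,(y+\sigma(1-|y|))\,\ell_{n-1}\big),$$
and the first factor commutes with everything else that occurs.  There is a unital
$*$-homomorphism on $C([-1,1],B^1)$ which fixes $B^1$ and takes the identity function to
$y$.  Applying it, we see that the $\limsup$ over $m$ of the left side of (1) is at most
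$$\max_{|x|\le1}\big\|\Ad\big(e^{t(x+\sigma(1-|x|))\ell_{n-1}}\big)(\alpha_{n-1}(a))
-\alpha_k(a)\big\| .$$
Since $|x+\sigma(1-|x|)|\le1$, this is less than $\varepsilon\|\alpha_k(a)\|$ by the
inductive hypothesis.  The pairs $(\sigma,a)$ with $a\in E_k$ and $\|\alpha_k(a)\|=1$ form
a compact set, on which the left side of (1) is Lipschitz uniformly in $m$.  So for large
$m$, (1) holds for all of them at once.

As $m\to\infty$ we have $\|\alpha_{n-1}(v_m^s)-v_m^s\|\to0$, and the norms of the
$\alpha_n$ stay bounded.  Since $e^{2t}<2$, this gives (2).  Since $\pi(y_m)\to0$
strongly, we have $T^{\pm1}\to1$ and $\ell_n\to\ell_{n-1}$ strongly on $H$.  This gives
(3).  Next, by \eqref{three} and centrality,
$$(\ell_{n-1}y_m)^pv_m^s\xi-v_m^s(s\ell_{n-1})^p\xi\to0$$
for each $p\geq 0$ and $\xi\in H$.  Summing the exponential series,
$$\alpha_n(v_m^s)\xi=Tv_m^s\xi+o(1)=v_m^se^{ts\ell_{n-1}}\xi+o(1) .$$
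For each $\eta\in H$ we have $(1-|y_m|)^{\frac12}v_m^s\eta\to0$ by \eqref{three}, and
hence $(\ell_n-s)v_m^s\eta\to0$.  Taking $\eta=e^{ts\ell_{n-1}}\xi_i$ gives (4).

Fix such an $m$, and let $E_n$ be any finite dimensional subspace satisfying (5).  The
case $k=n$ of (1) holds by \eqref{exp}, whatever $E_n$ is.  This completes the induction.

{\em The algebra.} \ By (5), $E=\bigcup_nE_n$ is a subalgebra of $B$.  By (1) with
$\sigma=0$, the sequence $(\alpha_n(a))$ is bounded for $a\in E$.  Its class $\theta(a)$
defines a homomorphism $\theta:E\to B_\infty$, with
\begin{equation}\label{near}
\|\theta(a)-\alpha_k(a)\|\le\varepsilon\|\alpha_k(a)\|,\qquad a\in E_k .
\end{equation}
Let $A$ be the closure of $\theta(E)$.  Since $b_k\in\alpha_k(E_k)$, every contraction in
$B$ is within $\varepsilon$ of $A$.  By \eqref{near}, every contraction in $A$ is within
$\varepsilon/(1-\varepsilon)$ of $B$.  So $d(A,B)<\delta$.  By (2), (5), and
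\eqref{near}, the sequences $(\theta(w_n^s))_n$ are central in $A$.

By (3), the strong limits
$$\ell=\lim_n\pi(\ell_n),\qquad\rho(\theta(a))=\lim_n\pi(\alpha_n(a)),\quad a\in E,$$
exist.  The second formula defines a contractive homomorphism on $\theta(E)$, which
extends to a representation $\rho$ of $A$.  By (1) we have
$\|\rho(\theta(a))-\pi(\alpha_k(a))\|\le\varepsilon\|\alpha_k(a)\|$ for $a\in E_k$.  If
$\xi,\eta$ were unit vectors with $\rho(A)\xi\perp\eta$, it would follow that
$|\langle b\xi,\eta\rangle|\le\varepsilon\|b\|$ for all $b\in B$, contradicting
Kaplansky's density theorem.  So $\rho$ is irreducible.

For $i\le n$, summing the estimates in (3) over the later stages gives
$$\|\rho(\theta(w_n^s))\xi_i-\alpha_n(w_n^s)\xi_i\|\le2^{-n},\qquad
\|(\ell-\pi(\ell_n))\,\alpha_n(w_n^s)\xi_i\|\le2^{-n} .$$
Together with (4), this shows that the central sequences $(\theta(w_n^s))_n$ satisfy
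\eqref{hyp} for each $\xi_i$, and hence for all $\xi\in H$.  By Lemma \ref{low},
$\kappa(A)\ge t>0$.  By Proposition \ref{zero}, $A$ is not isomorphic to a $C^*$-algebra.

{\em Amenability.} \ Suppose that $B$ is nuclear, hence amenable \cite{H2}.  We use the
freedom to enlarge $E_n$ after $\alpha_n$ has been chosen.  Let $F_n$ be a basis of
$E_{n-1}$ containing $F_{n-1}$.  There is a constant $K$, independent of $n$, and an
element $d_n$ of the algebraic tensor product $B\otimes B$, such that
$$\|d_n\|<K,\qquad\|bd_n-d_nb\|<2^{-n},\qquad\|\mult(d_n)b-b\|<2^{-n}$$
for $b\in\alpha_n(F_n)$.  The first two norms are projective norms.  Write $d_n$ and each
$bd_n-d_nb$ as a finite sum $\sum_ix_i\otimes x_i'$ for which $\sum_i\|x_i\|\|x_i'\|$
obeys the same bound.  Choose $E_n$ so large that $\alpha_n(E_n)$ contains all of these
$x_i$ and $x_i'$, and the elements $\mult(d_n)b-b$.

The map $\beta_n=\theta\circ\alpha_n^{-1}$ is a homomorphism on $\alpha_n(E)$, and by
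\eqref{near} it has norm at most $2$ on $\alpha_n(E_n)$.  So
$d_n'=(\beta_n\otimes\beta_n)(d_n)$ has norm at most $4K$ in $A\hat\otimes A$, and for
$a\in F_n$,
$$\|\theta(a)d_n'-d_n'\theta(a)\|\le4\cdot2^{-n},\qquad
\|\mult(d_n')\theta(a)-\theta(a)\|\le2\cdot2^{-n} .$$
Since $\theta(\bigcup_nF_n)$ has dense span in $A$, the algebra $A$ is amenable.
\end{proof}

\section{Appendix: An amenable algebra which is never approximately unital}

In the theory of \cite{BHN,BN} an open projection is the weak* limit of a cai for a
hereditary subalgebra.  An amenable algebra has a {\em bounded} approximate identity, and
one might hope to turn this into a cai by passing to an equivalent operator algebra
norm.  The following example shows that this cannot always be done.  It also gives a
separable counterexample to the question in the introduction inside a finite von Neumann
algebra of type I.

\begin{theorem}\label{app}  There is a separable amenable closed subalgebra of a
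countable product of matrix algebras which is not isomorphic to any operator algebra with
a cai.
\end{theorem}

\begin{proof}  Hilbert space has a Schauder basis $(g_k)$ which is not unconditional
\cite{Bab}.  Let $P_k$ be the $k$th partial sum projection, with $P_0=0$, and let
$K=\sup_k\|P_k\|$.  For a finite set $x\subset\Ndb$ let
$H_x={\rm Span}\{g_1,\dots,g_{|x|}\}$.  Let $B_n$ be the direct sum of the $C^*$-algebras
$B(H_y)$ over all $y\subset\{1,\dots,n\}$.  Define $\theta_n:B_n\to\prod_xB(H_x)$ by
$$\theta_n(b)_x=b_y\,P_{|y|}\big|_{H_x},\qquad\text{where }y=x\cap\{1,\dots,n\}.$$
This is a homomorphism of norm at most $K$.  If $b'\in B_{n+1}$ is given by
$b'_y=\theta_n(b)_y$ then $\theta_{n+1}(b')=\theta_n(b)$.  So the ranges of the $\theta_n$
increase, and by Lemma \ref{af} the closure $A$ of their union is separable and amenable.

Let $p_n=\theta_n(1)-\theta_{n-1}(1)$, where $\theta_0(1)=0$.  This is a bounded sequence,
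and $p_n$ annihilates $\theta_{n-1}(B_{n-1})$ on both sides.  So $ap_n\to0$ and $p_na\to0$
for all $a\in A$.  If $x=\{n_1<\cdots<n_m\}$ then the $x$-coordinate of $p_{n_k}$ is the
restriction of $P_k-P_{k-1}$ to $H_x$.  Since the basis is not unconditional, it follows
that for every subsequence $(p_{n_k})$ the finite sums $\sum_{k\in J}p_{n_k}$ are
unbounded.

Suppose that $\varphi$ is an isomorphism from $A$ onto an operator algebra with a cai, and
put $q_n=\varphi(p_n)$.  That cai is also a cai for the $C^*$-algebra generated by
$\varphi(A)$ (see \cite[Section 2.1]{BLM}).  Hence $bq_n\to0$ and $q_nb\to0$ for every $b$
in this $C^*$-algebra, and in particular for $b=q_k^*$.  So there is a subsequence with
$$\|q_{n_k}^*q_{n_l}\|\le4^{-l},\qquad\|q_{n_l}q_{n_k}^*\|\le4^{-l},\qquad k<l .$$
By the Cotlar-Stein lemma, every finite sum $\sum_{k\in J}q_{n_k}$ has norm at most
$1+\sup_n\|q_n\|$.  This contradicts the previous paragraph.
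\end{proof}

\begin{xrem}  The unitization of this algebra $A$ is amenable too.  The theorem says that
its codimension one ideal $A$ is not a hereditary subalgebra in the sense of \cite{BHN},
and so is not supported by an open projection, for any equivalent operator algebra norm.
\end{xrem}

\begin{thebibliography}{99}

\bibitem{Ake} C. A. Akemann, {\em The general Stone-Weierstrass problem}, J. Funct. Anal.
{\bf 4} (1969), 277--294.

\bibitem{Ar} H. Araki, {\em Gibbs states of a one dimensional quantum lattice}, Comm.
Math. Phys. {\bf 14} (1969), 120--157.

\bibitem{Bab} K. I. Babenko, {\em On conjugate functions}, Dokl. Akad. Nauk SSSR {\bf 62}
(1948), 157--160.

\bibitem{BHN} D. P. Blecher, D. M. Hay, and M. Neal, {\em Hereditary subalgebras of
operator algebras}, J. Operator Theory {\bf 59} (2008), 333--357.

\bibitem{BLM} D. P. Blecher and C. Le Merdy, {\em Operator algebras and their modules: an
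operator space approach}, Oxford Univ. Press, Oxford, 2004.

\bibitem{BN} D. P. Blecher and M. Neal, {\em Open projections in operator algebras I:
Comparison theory}, Studia Math. {\bf 208} (2012), 117--150; arXiv:1109.5171.

\bibitem{Ch} Y. Choi, {\em On commutative, operator amenable subalgebras of finite von
Neumann algebras}, J. Reine Angew. Math. {\bf 678} (2013), 201--222.

\bibitem{CFO} Y. Choi, I. Farah, and N. Ozawa, {\em A nonseparable amenable operator
algebra which is not isomorphic to a $C^*$-algebra}, Forum Math. Sigma {\bf 2} (2014), e2.

\bibitem{CSSWW} E. Christensen, A. M. Sinclair, R. R. Smith, S. A. White, and W. Winter,
{\em Perturbations of nuclear $C^*$-algebras}, Acta Math. {\bf 208} (2012), 93--150.

\bibitem{Co} A. Connes, {\em On the cohomology of operator algebras}, J. Funct. Anal.
{\bf 28} (1978), 248--253.

\bibitem{CL} P. C. Curtis, Jr. and R. J. Loy, {\em A note on amenable algebras of
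operators}, Bull. Austral. Math. Soc. {\bf 52} (1995), 327--329.

\bibitem{Dix} J. Dixmier, {\em Les moyennes invariantes dans les semi-groupes et leurs
applications}, Acta Sci. Math. (Szeged) {\bf 12} (1950), 213--227.

\bibitem{Gi} J. A. Gifford, {\em Operator algebras with a reduction property}, J. Aust.
Math. Soc. {\bf 80} (2006), 297--315.

\bibitem{Gl1} J. Glimm, {\em On a certain class of operator algebras}, Trans. Amer. Math.
Soc. {\bf 95} (1960), 318--340.

\bibitem{Gl2} J. Glimm, {\em Type I $C^*$-algebras}, Ann. of Math. {\bf 73} (1961),
572--612.

\bibitem{H1} U. Haagerup, {\em Solution of the similarity problem for cyclic
representations of $C^*$-algebras}, Ann. of Math. {\bf 118} (1983), 215--240.

\bibitem{H2} U. Haagerup, {\em All nuclear $C^*$-algebras are amenable}, Invent. Math.
{\bf 74} (1983), 305--319.

\bibitem{J1} B. E. Johnson, {\em Approximate diagonals and cohomology of certain
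annihilator Banach algebras}, Amer. J. Math. {\bf 94} (1972), 685--698.

\bibitem{J2} B. E. Johnson, {\em A counterexample in the perturbation theory of
$C^*$-algebras}, Canad. Math. Bull. {\bf 25} (1982), 311--316.

\bibitem{KK} R. V. Kadison and D. Kastler, {\em Perturbations of von Neumann algebras I:
Stability of type}, Amer. J. Math. {\bf 94} (1972), 38--54.

\bibitem{KOS} A. Kishimoto, N. Ozawa, and S. Sakai, {\em Homogeneity of the pure state
space of a separable $C^*$-algebra}, Canad. Math. Bull. {\bf 46} (2003), 365--372.

\bibitem{MP} L. W. Marcoux and A. I. Popov, {\em Abelian, amenable operator algebras are
similar to $C^*$-algebras}, Duke Math. J. {\bf 165} (2016), 2391--2406.

\bibitem{ORT} E. Ortega, M. R{\o}rdam, and H. Thiel, {\em The Cuntz semigroup and
comparison of open projections}, J. Funct. Anal. {\bf 260} (2011), 3474--3493.

\bibitem{Roy} J. Roydor, {\em Dual operator algebras close to injective von Neumann
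algebras}, Pacific J. Math. {\bf 293} (2018), 407--426.

\bibitem{Ru} V. Runde, {\em Lectures on amenability}, Lecture Notes in Math. 1774,
Springer, Berlin, 2002.

\bibitem{Sh} M. V. \v{S}e\u{\i}nberg, {\em A characterization of the algebra $C(\Omega)$
in terms of cohomology groups}, Uspekhi Mat. Nauk {\bf 32} (1977), no. 5, 203--204.

\bibitem{Vi} A. Vignati, {\em An algebra whose subalgebras are characterized by density},
J. Symb. Log. {\bf 80} (2015), 1066--1074.

\bibitem{Vo} D. Voiculescu, {\em A non-commutative Weyl-von Neumann theorem}, Rev.
Roumaine Math. Pures Appl. {\bf 21} (1976), 97--113.

\bibitem{Wi} G. A. Willis, {\em When the algebra generated by an operator is amenable},
J. Operator Theory {\bf 34} (1995), 239--249.

\end{thebibliography}

\end{document}
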